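\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mc}{\mathcal}
\newcommand{\en}{\mathsf{e}}
\newcommand{\la}{\lessapprox}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title{\textsc{\Large\textbf{Global Non-Decaying Solutions of the Two-Dimensional Cubic Schr\"odinger Equation}}}
\author{Claude}
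\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D defocusing cubic Schr\"odinger (Gross-Pitaevskii) equation for bounded data of infinite mass and energy. Global existence for general bounded data was recently obtained on the line through complete integrability, a tool which is not available in two dimensions.

We prove global well-posedness, with polynomial bounds, for every smooth bounded datum on the cylinder $\R\times\T$. We prove the same in the plane for smooth bounded data whose Ginzburg-Landau energy in balls of radius $r$ is $O(r^{1+\epsilon})$. The proof combines a balance of energy on large balls with a bound on the creation of waves fast enough to cross them.
\end{abstract}

{\footnotesize\textbf{Mathematics Subject Classification (MSC2020):} 35Q55 (main), 35A01, 35B45, 42B37 (secondary).}

\section{Introduction}

This article deals with the defocusing cubic Schr\"odinger equation
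\begin{equation}\label{eq:NLS}
i\partial_t u+\Delta u=|u|^2u,\qquad u(0)=u_0,
\end{equation}
where the space variable $x=(x_1,x_2)$ lies in the cylinder $\M=\R\times\T$, with $\T=\R/2\pi\Z$, or in the plane $\M=\R^2$. The datum belongs to the space $C_b^\infty(\M)$ of functions which are bounded together with all their derivatives. For $m\in\{0,1\}$, the function $\psi=e^{imt}u$ solves $i\partial_t\psi+\Delta\psi=(|\psi|^2-m)\psi$, which is the Gross-Pitaevskii equation when $m=1$. The corresponding energy density is
\[
\en(u)=\frac12|\nabla u|^2+\frac14\big(|u|^2-m\big)^2 .
\]
Our aim is to construct global solutions when neither $|u_0|^2$ nor $\en(u_0)$ is integrable.

\subsection{Presentation of the Problem}

A condensate or an optical field which fills an unbounded region has, as a rule, infinite energy. Simple examples are a sum of waves with incommensurable periods, such as
\begin{equation}\label{eq:example}
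u_0(x)=c_1\cos x_1+c_2\cos(\sqrt2\,x_1)+c_3\cos x_2,
\end{equation}
an irregular stack of dark solitons in a channel, or a dark soliton in the plane which is perturbed along its whole length. Such data have local solutions. Whether these are global is not decided by the conservation laws, because the conserved integrals diverge.

One can try to use the energy contained in a ball of large radius $\ell$ instead. The difficulty is that a wave of frequency $N$ travels at speed $2N$, so the flux through the boundary is small only if frequencies $N\gtrsim\ell$ carry almost no energy. This has to be proved for a nonlinear evolution whose energy is as large as the volume of the ball.

A heuristic count shows what is needed. On the cylinder, the ball contains an energy of order $\ell$. If this energy concentrates, it produces a peak of height $\ell^{1/2}$ and frequency $\ell^{1/2}$, which evolves on the time scale $\ell^{-1}$. A unit of time is thus $\ell$ nonlinear time units, during which frequencies must grow by a factor smaller than $\ell^{1/2}$. Takaoka's bound $t^{\frac{s-1}{2}+}$ for the $H^s(\R\times\T)$ norm of finite energy solutions \cite{Tak} corresponds to a factor $\ell^{\frac12+}$, and just misses this. We need a power improvement, and we need it in norms which are only uniformly local.

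\subsection{Previous and Related Results}

\subsubsection{Bounded Data in One Dimension}

Dodson, Soffer and Spencer \cite{DSS1} pointed out global existence for smooth bounded data as an open problem, and solved it on the lattice and for a regularized nonlinearity. Local solutions for almost periodic data were constructed by Oh \cite{Oh}, and global solutions for slowly decaying data in \cite{DSS2,Sch,K1}.

On the line, the problem for the cubic equation was settled in 2026. Kotani, Wang, Xu and Zhang \cite{KWXZ} proved global well-posedness for both signs in the modulation space $M^{\infty,1}_5(\R)$, and Klaus \cite{K2} did so for the defocusing sign in $M^{\infty,1}(\R)$. Both proofs rest on the Zakharov-Shabat spectral problem, and neither applies once the datum depends on a second variable.

\subsubsection{Non-Vanishing Data in Two Dimensions}

The global theory of the 2D Gross-Pitaevskii equation was developed for finite Ginzburg-Landau energy \cite{Gallo,Ger,Gou}. Bethuel and Smets \cite{BS} extended it to finitely many vortices with non-zero total degree, where the energy diverges logarithmically. We do not know of an earlier global result for the two-dimensional equation \eqref{eq:NLS} which covers all smooth bounded data on a non-compact surface, or the data \eqref{eq:example} for arbitrary coefficients.

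\subsubsection{Local Energy and Bilinear Estimates}

Energy estimates on balls whose radius is chosen according to the final time are used in \cite{DSS1}, and for plane fluids by Zelik \cite{Z}, Gallay \cite{G}, and Cobb and Koch \cite{CK}. Section \ref{s:global} follows this scheme. As in \cite{CK}, we control all radii above a threshold at once.

Lemma \ref{l:bil} is a version of the bilinear virial identity of Planchon and Vega \cite{PV} and of Colliander, Grillakis and Tzirakis \cite{CGT}. Ifrim and Tataru \cite{IT} apply such identities to frequency localized parts of a nonlinear solution, as we do. Our use of the temporal frequency is a variant of the energies with time derivatives of Planchon, Tzvetkov and Visciglia \cite{PTV}. The orthogonality of resonant frequencies is exploited in \cite{CKSTT,Tak}, and Strichartz estimates on frequency dependent time intervals go back to \cite{BGT}.

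\subsection{Main Result and Overview of the Paper}

\begin{thm}\label{t:main}
There are absolute constants $\epsilon,\kappa>0$ with the following property. Let $u_0\in C^\infty_b(\M)$, and assume one of the following:
\begin{enumerate}[(i)]
\item $\M=\R\times\T$;
\item $\M=\R^2$ and, for some $m\in\{0,1\}$ and $A_0>0$,
\begin{equation}\label{eq:growth}
\sup_{x_0\in\M}\int_{B(x_0,r)}\en(u_0)\dd x\le A_0\,r^{1+\epsilon}\qquad\text{for all }r\ge1 .
\end{equation}
\end{enumerate}
Then \eqref{eq:NLS} has a unique solution $u\in C(\R;C_b^\infty(\M))$. For every $T>0$, the map $u_0\mapsto u$ is continuous from $C_b^\infty$ to $C([-T,T];C_b^\infty)$ at such data. Moreover, for every $j\ge0$,
\begin{equation}\label{eq:poly}
\|\nabla^j u(t)\|_{L^\infty}\le C(j,u_0)\,(1+|t|)^{\kappa(j+1)}\qquad\text{for all }t\in\R.
\end{equation}
\end{thm}

\begin{rmk}
In case (i) there is no condition of size, decay or recurrence. By rotation and scaling, it covers every smooth bounded datum in the plane which is periodic in one direction, including \eqref{eq:example}. Case (ii) requires no symmetry. It covers any finite product of line solitons, plus any $C_b^\infty$ perturbation supported within bounded distance of the lines.
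\end{rmk}

\begin{rmk}
We do not solve the problem for arbitrary bounded data in the plane. There a ball contains an energy of order $\ell^2$, concentration alone produces the frequency $\ell$, and our argument has no room left. We have not optimized $\epsilon$, $\kappa$ or the regularity of the data.
\end{rmk}

The proof has three parts.

\medskip
\textbf{Creation of high frequencies.} Suppose that balls of radius about $N$ contain an energy of about $N$. We show that the nonlinearity can change the mass at frequency $N$ only by a small fraction of the mass at comparable frequencies (Theorem \ref{t:gain}). We measure frequency through the time variable. The low frequencies then act on a fast wave only through the time derivative of the potential which they create.

\medskip
\textbf{Three wave interactions.} The hardest term couples three fast waves through a large, slowly varying background. If the three waves are nearly parallel to the $x_2$ axis, they are not resonant. Otherwise two of them have different velocities in the non-compact direction $x_1$, and a virial identity limits how often they can meet.

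\medskip
\textbf{Energy balance.} Once fast waves are excluded, the energy flux through a large sphere is small. The local energy then controls the $L^\infty$ norm up to a logarithm, which closes the argument.

\subsubsection*{Layout of the Paper}

Section \ref{s:spaces} contains the linear estimates and Section \ref{s:local} the local theory. Section \ref{s:high} is the main part of the paper and controls the high frequencies. Theorem \ref{t:main} is proved in Section \ref{s:global}.

\section*{Notation and Conventions}

\begin{itemize}
\item We set $L=i\partial_t+\Delta$ and $F(u)=|u|^2u$. Functions on the cylinder are identified with periodic functions on $\R^2$, but balls $B(x_0,r)$ are those of $\M$.

\item The \emph{spectrum} of a function is the support of its Fourier transform. Plane waves are written $e^{i(\xi\cdot x-\omega t)}$, so that $L$ has symbol $\omega-|\xi|^2$.

\item The function $\varphi\in C^\infty_c(\R)$ is even, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The multiplier $P_{\le K}$ has symbol $\varphi(|\xi|/K)$, and $P_{>K}=1-P_{\le K}$. We set $P_1=P_{\le1}$, and $P_M=P_{\le M}-P_{\le M/2}$ for dyadic $M\ge2$.

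\item The multiplier $S_K$ has symbol $\varphi(|\xi|/K)\varphi(\omega/K^2)$. This symbol equals $1$ on the box $\mc B_K=\{|\xi|\le K,\ |\omega|\le K^2\}$. Adding spectra shows that
\begin{equation}\label{eq:support}
(1-S_K)F(S_{K/8}f)=0\qquad\text{and}\qquad P_MF(P_{\le M/16}f)=0\quad(M\ge 2).
\end{equation}

\item We fix a real Schwartz function $\chi$ on $\R$, with spectrum in $[-1,1]$ and $\chi\ge1$ on $[-\pi,\pi]$. For $\ell\ge1$, we denote by $\chi_\ell$ any translate of $\chi(x_1/\ell)$ if $\M=\R\times\T$, and any translate of $\chi(x_1/\ell)\chi(x_2/\ell)$ if $\M=\R^2$.
\end{itemize}

\section{Function Spaces and Linear Estimates}\label{s:spaces}

\begin{defi}[Uniformly local norms]
For $\ell\ge1$, we set $\|f\|_{L^q_\ell}=\sup_{x_0}\|f\|_{L^q(B(x_0,\ell))}$. When $\ell$ is fixed and $f$ is defined on $\R\times\M$, we write
\[
\|f\|_{p,q}=\sup_{|I|=1}\ \sup_{x_0}\|f\|_{L^p(I;L^q(B(x_0,\ell)))},\qquad \|f\|_q=\|f\|_{q,q},
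\]
where $I$ runs over time intervals, and
\[
[f]=\|f\|_{\infty,2}+\ell^{-1}\|Lf\|_{\infty,2},\qquad
\mc D(f)=\|f\|_{\infty,2}^2+\|\im(\bar f\,Lf)\|_1 .
\]
We denote by $\mc F$ the set of $f\in C_b^\infty(\R\times\M)$ with spectrum in $\{|\xi|\le2\ell\}$.
\end{defi}

The norms $\|\cdot\|_{p,q}$ obey H\"older's inequality and are invariant under space-time translations. Convolution with a finite measure is therefore bounded on them, and we use this without further comment.

We have $\|f\|_{L^2_\ell}\le\|f\|_{L^2_{\ell'}}\lesssim(\ell'/\ell)\|f\|_{L^2_\ell}$ for $\ell'\ge\ell$. The norm $\|f\|_{L^2_\ell}$ is comparable to the supremum of $\|\chi_\ell f\|_{L^2}$ over translates, and $\|f\nabla^j\chi_\ell\|_{L^2}\lesssim\ell^{-j}\|f\|_{L^2_\ell}$. The Bernstein inequalities keep their usual form:
\[
\|P_{>K}f\|_{L^q_\ell}\lesssim K^{-1}\|\nabla f\|_{L^q_\ell},\qquad
\|\nabla P_{\le K}f\|_{L^q_\ell}\lesssim K\|f\|_{L^q_\ell},\qquad
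\|P_{\le K}f\|_{L^\infty}\lesssim K\|f\|_{L^2_\ell},
\]
the last one for $K\ge1$. Finally, every smooth function satisfies the mass identity
\begin{equation}\label{eq:mass}
\partial_t|f|^2+2\dv\im(\bar f\nabla f)=2\im(\bar f\,Lf).
\end{equation}

\begin{lemma}\label{l:flow}
If $f\in L^2_\ell$ has spectrum in $\{|\xi|\le K\}$, then $\|e^{it\Delta}f\|_{L^2_\ell}\lesssim(1+K|t|/\ell)\|f\|_{L^2_\ell}$.
\end{lemma}

\begin{proof}
On such functions, $e^{it\Delta}$ is a convolution with a Schwartz kernel, so all the norms are finite. Let $\ell'=\ell+K|t|$. By \eqref{eq:mass}, the derivative of $\|\chi_{\ell'}e^{it'\Delta}f\|^2_{L^2}$ with respect to $t'$ is $O\big(\frac K{\ell'}\|e^{it'\Delta}f\|^2_{L^2_{\ell'}}\big)$. Gr\"onwall's lemma gives $\|e^{it\Delta}f\|_{L^2_{\ell'}}\lesssim\|f\|_{L^2_{\ell'}}$, and we compare the norms.
\end{proof}

\begin{lemma}\label{l:ell}
Let $K,\Omega\ge1$ and $c>0$.
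\begin{enumerate}[(i)]
\item If $f\in C_b^\infty(\R\times\M)$ has spectrum in $\big\{|\omega-|\xi|^2|\ge c(K^2+|\omega|+|\xi|^2)\big\}$, then $\|f\|_{\infty,2}\lesssim_cK^{-2}\|Lf\|_{\infty,2}$. We then say that $f$ is \emph{elliptic at scale} $K$.
\item If $f\in\mc F$, then $\|f-\varphi(L/\Omega)f\|_{\infty,2}\lesssim\Omega^{-1}\|Lf\|_{\infty,2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $p=\omega-|\xi|^2$ and $\Lambda=(K^4+\omega^2+|\xi|^4)^{1/2}$. Then $f$ is obtained from $Lf$ by the multiplier $\big(1-\varphi(4p/c\Lambda)\big)/p$. By parabolic scaling, the dyadic part of this symbol where $\Lambda\approx4^jK^2$ has a kernel of $L^1$ norm $O(4^{-j}K^{-2})$. We sum over $j\ge0$.

(ii) The operator $\varphi(L/\Omega)$ is an average of the operators $e^{i\sigma L}f(t)=e^{i\sigma\Delta}f(t-\sigma)$ against a Schwartz function of $\Omega\sigma$ of total mass one. By Lemma \ref{l:flow} and the fundamental theorem of calculus, $\|f-e^{i\sigma L}f\|_{\infty,2}\lesssim|\sigma|(1+|\sigma|)\|Lf\|_{\infty,2}$.
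\end{proof}

The only outside result that we need is the Strichartz estimate
\begin{equation}\label{eq:TT}
\|e^{it\Delta}\phi\|_{L^4([0,1]\times\M)}\le C\|\phi\|_{L^2(\M)} .
\end{equation}
It is classical in the plane (see \cite{Tao}), and is due to Takaoka and Tzvetkov \cite{TT} on the cylinder.

\begin{lemma}\label{l:str}
If $f\in\mc F$, then $\|f\|_4^4\lesssim\|f\|_{\infty,2}^3\big(\|f\|_{\infty,2}+\|Lf\|_{1,2}\big)$.
\end{lemma}

\begin{proof}
Let $A=\|f\|_{\infty,2}$ and $|I|=1$. Since $\|\nabla f\|_{\infty,2}\lesssim\ell A$, we have $\|L(\chi_\ell f)\|_{L^1(I;L^2)}\lesssim A+\|Lf\|_{1,2}$. Divide $I$ into $O(1+\|Lf\|_{1,2}/A)$ intervals on which this norm is at most $A$. On each of them, \eqref{eq:TT} and Duhamel's formula bound the $L^4$ norm of $\chi_\ell f$ by $CA$. We add the fourth powers.
\end{proof}

\begin{lemma}\label{l:bil}
Let $f,h\in\mc F$, where $h$ has spectrum in $\{|\xi|\le\lambda\}$ with $\lambda\ge1$. Suppose that one of the two functions has spectrum in $\{\xi_j\le\alpha\}$ and the other in $\{\xi_j\ge\alpha+\nu\}$, where $j\in\{1,2\}$, $\alpha\in\R$ and $\nu\ge4$. Then
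\begin{equation}\label{eq:bil1}
\|fh\|_2^2\lesssim\frac{\lambda\ell}{\nu}\,[f]^2[h]^2 .
\end{equation}
If $j=1$, we also have
\begin{equation}\label{eq:bil2}
\|fh\|_2^2\lesssim\frac\lambda\nu\Big(\mc D(f)\|h\|_{\infty,2}^2+\mc D(h)\|f\|_{\infty,2}^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let first $j=1$. Set $\tilde f=\chi_\ell f$ and
\[
\rho_f=\int|\tilde f|^2\dd x_2,\qquad p_f=2\int\im(\bar{\tilde f}\partial_1\tilde f)\dd x_2,
\]
and likewise for $h$. By \eqref{eq:mass}, the function $\partial_t\rho_f+\partial_1p_f$ has norm $O(\mc D(f))$ in $L^1(I\times\R)$ whenever $|I|=1$. We differentiate $\iint_{x_1>y_1}\rho_f(x_1)\rho_h(y_1)\dd x_1\dd y_1$ in time and integrate over $I$, to obtain
\[
\Big|\int_I\int(p_f\rho_h-\rho_fp_h)\dd x_1\dd t\Big|\lesssim\mc D(f)\|h\|_{\infty,2}^2+\mc D(h)\|f\|_{\infty,2}^2 .
\]
The inner integral equals $2\im\int\bar\Gamma\,\partial_1\Gamma$, where $\Gamma(x_1,x_2,y_2)=\tilde f(x_1,x_2)\overline{\tilde h(x_1,y_2)}$. The frequencies of $\Gamma$ in $x_1$ all have the same sign, and their modulus is at least $\nu-2$. By Plancherel's theorem, the inner integral has a fixed sign, and its modulus is at least $\nu\int\rho_f\rho_h\dd x_1$. Bernstein's inequality in $x_2$ gives $\sup_{x_2}|\tilde h|^2\lesssim\lambda\rho_h$. This proves \eqref{eq:bil2}, and also \eqref{eq:bil1} because $\mc D(f)\lesssim\ell[f]^2$.

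In the plane, the case $j=2$ is symmetric. On the cylinder, we work on $\R^2$ with $\tilde f=\chi(x_2)\chi_\ell f$ and exchange the variables. The new weight adds $O(\|f\|_{\infty,2}\|\nabla f\|_{\infty,2})=O(\ell[f]^2)$ to the source term, so \eqref{eq:bil1} still follows.
\end{proof}

\section{Definition of a Solution and Local Theory}\label{s:local}

\begin{defi}
A \emph{solution} on an interval $I\ni0$ is a function $u\in C(I;C_b^\infty(\M))$ which satisfies \eqref{eq:NLS}. It is then smooth in time as well.
\end{defi}

\begin{prop}\label{p:local}
Every $u_0\in C_b^\infty(\M)$ has a unique maximal solution. If its forward lifespan $T^*$ is finite, then $\sup_{0\le t<T^*}\|u(t)\|_{L^\infty}=\infty$. On compact subintervals of the lifespan, the solution depends continuously on $u_0$.
\end{prop}

\begin{proof}
For $s\ge1$, consider the Banach space $X^s$ with norm $\sum_MM^s\|P_Mf\|_{L^2_M}$, the sum being over dyadic $M\ge1$. We have $\|\nabla^jf\|_{L^\infty}\lesssim\|f\|_{X^{j+1}}$, and $C_b^j\subset X^s$ for $j>s+1$. Hence $C_b^\infty=\bigcap_sX^s$, with the same topology.

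By Lemma \ref{l:flow}, $e^{it\Delta}$ has norm $O(1+|t|)$ on $X^s$. It is strongly continuous, since functions with compact spectrum are dense and $\Delta$ is bounded on each frequency band. For $M\ge16$ we have $P_M(P_{\le M/16}f\,P_{\le M/16}h)=0$. Hence, for all $M$,
\[
\|P_M(fh)\|_{L^2_M}\lesssim\sum_{M'\ge M/8}\Big(\|h\|_{L^\infty}\|P_{M'}f\|_{L^2_{M'}}+\|f\|_{L^\infty}\|P_{M'}h\|_{L^2_{M'}}\Big).
\]
Thus $X^s$ is an algebra, and $\|F(u)\|_{X^s}\lesssim_s\|u\|_{L^\infty}^2\|u\|_{X^s}$. Every solution satisfies Duhamel's formula, because each $P_Mu$ solves a linear differential equation with a bounded generator. The statement now follows from the contraction principle in $C(I;X^s)$ and from Gr\"onwall's lemma.
\end{proof}

\section{Control of High Frequencies}\label{s:high}

Throughout this section, $\delta\in\,]0,\frac1{100}[$ is an absolute constant, which is fixed at the end of the proof of Theorem \ref{t:gain}. We set $s_0=\lceil20/\delta\rceil$. For a solution $u$, the local energy is
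\[
\mc E_\ell(t)=\sup\int\chi_\ell^2\,\en(u(t))\dd x,
\]
where the supremum is over all translates of the weight. Given a dyadic number $N$, we say that a solution on $[0,T]$ satisfies $(H_N)$ if
\begin{equation}\tag{$H_N$}
T\le N^{\delta/2},\qquad\sup_{[0,T]}\mc E_{N^{1+\delta}}(t)\le N^{1+2\delta},\qquad\sup_{[0,T]}\|u(t)\|_{L^\infty}^2\le N^{1+2\delta}.
\end{equation}

\subsection{The Main Estimate and Decay in Frequency}

\begin{thm}\label{t:gain}
For every integer $s\ge s_0$ there are constants $B$, $C$ and $N_0$, depending only on $s$, such that the following holds. Let $u$ be a solution on $[0,T]$ which satisfies $(H_N)$ for some dyadic $N\ge N_0$, and set $\ell=N^{1+\delta}$. Let $b\in[N^{-s},1]$ be such that
\begin{equation}\label{eq:env}
\sup_{[0,T]}\|P_Mu(t)\|_{L^2_\ell}\le b\min\big\{1,(N/M)^{s_0}\big\}\qquad\text{for all dyadic }M\ge N/B.
\end{equation}
Then
\begin{equation}\label{eq:gain}
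\sup_{[0,T]}\|P_Nu(t)\|_{L^2_\ell}\le C\sum_{N/8\le M\le8N}\|P_Mu_0\|_{L^2_\ell}+CN^{-\delta/4}b .
\end{equation}
\end{thm}

\begin{cor}\label{c:decay}
For every integer $s\ge s_0$ there are constants $C_s$ and $R_s(u_0)$ such that the following holds. If $R\ge R_s(u_0)$ is dyadic and the solution satisfies $(H_N)$ on $[0,T]$ for all dyadic $N\ge R$, then
\[
a_M:=\sup_{[0,T]}\|P_Mu(t)\|_{L^2_{M^{1+\delta}}}\le C_sR^{-\frac12+\delta}(R/M)^s\qquad\text{for all dyadic }M\ge R.
\]
\end{cor}

\begin{proof}[Proof (of Corollary \ref{c:decay})]
Bernstein's inequality and $(H_M)$ give $a_M\lesssim M^{-\frac12+\delta}$ for $M\ge R$. Since $u$ is smooth, $M^sa_M\to0$, so this quantity reaches its maximum over $M\ge R$ at some $N$. It suffices to prove that $N^sa_N\lesssim_sR^{s-\frac12+\delta}$. This is clear if $N<BR$.

If $N\ge BR$, then $a_M\le(N/M)^sa_N$ for all $M\ge N/B$. After comparing the radii of the balls, we see that \eqref{eq:env} holds with $b=C_s'a_N$ for some $C_s'\geq 1$. Moreover $b\le1$ for large $R$. If $b<N^{-s}$, then $N^sa_N\le1$. Otherwise, Theorem \ref{t:gain} and the smoothness of $u_0$ give
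\[
a_N\le C(s,u_0)N^{-s}+CC_s'N^{-\delta/4}a_N .
\]
For large $R$, the last term is absorbed, and $N^sa_N\le2C(s,u_0)\le R^{s-\frac12}$.
\end{proof}

\subsection{Proof of the Main Estimate}

In this subsection, implicit constants may depend on $s$ and $\delta$, and $N$ is large in terms of them. We write
\[
X\la X'\qquad\text{if}\qquad X\lesssim N^{C\delta}X'\ \text{ for some $C$ independent of $s$ and $\delta$}.
\]
In particular $\ell\la N$, $T\la1$ and $\log N\la1$. We write $O(N^{-\infty})$ for quantities which are $O(N^{-j})$ for every $j$. They are negligible because $b\ge N^{-s}$. We set
\[
\tau=N^{-1-3\delta},\qquad J=10(s+23),\qquad B_1=8^{J+2},\qquad B=2^{13}B_1 .
\]

\medskip
\textbf{STEP 1: short times.} Let $\beta(K)=\sup_{[0,T]}\|P_{>K}u(t)\|_{L^2_\ell}$. We have $\beta(K')\lesssim\beta(K)$ for $K'\ge2K$. The hypotheses give
\begin{equation}\label{eq:beta}
\beta(K)\la\frac{N^{1/2}}K\quad(K\ge1),\qquad\beta(K)\lesssim b\quad(K\ge2N/B),\qquad\beta(\ell/B_1)\lesssim N^{-20}b .
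\end{equation}
Let $N/8\le M\le8N$. By \eqref{eq:support}, we have $\|P_MF(u)\|_{L^2_\ell}\lesssim N^{1+2\delta}\beta(M/16)\lesssim N^{1+2\delta}b$. Duhamel's formula and Lemma \ref{l:flow} then yield
\begin{equation}\label{eq:short}
\|P_Mu(t)\|_{L^2_\ell}\lesssim\|P_Mu(t')\|_{L^2_\ell}+N^{-\delta}b\qquad\text{if }|t-t'|\le10\tau .
\end{equation}
We may therefore assume that $T\ge10\tau$, and it suffices to prove \eqref{eq:gain} for $t\in[2\tau,T-2\tau]$.

\medskip
\textbf{STEP 2: truncation in time and in frequency.} Choose $\eta\in C_c^\infty(]0,T[)$ with $0\le\eta\le1$, with $\eta=1$ on $[\tau,T-\tau]$, and with $|\eta^{(j)}|\lesssim_j\tau^{-j}$. For $0\le j\le J$, let $w_j=\eta^{3^j}u$, extended by zero to all times. Then $\|w_j\|_{\infty,2}\lesssim N^2$ and
\[
Lw_{j+1}=F(w_j)+\zeta_jw_j,\qquad\zeta_j=i\,3^{j+1}\eta'\eta^{2\cdot3^j-1}.
\]
We first show that high temporal frequencies are controlled by high spatial ones. Set $\gamma_j(K)=\|(1-S_K)w_j\|_{\infty,2}$, and let $K\ge N^{3/5}$.

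Since $K^2\tau\ge N^{1/10}$, the function $\zeta_j$ is uniformly within $O(N^{-\infty})$ of a function of size $O(\tau^{-1})$ with spectrum in $\{|\omega|\le K^2/2\}$. The product of the latter with $S_{K/8}w_j$ is annihilated by $1-S_K$. Together with \eqref{eq:support}, this gives
\begin{equation}\label{eq:rec}
\|(1-S_K)F(w_j)\|_{\infty,2}+\|(1-S_K)Lw_{j+1}\|_{\infty,2}\lesssim\tau^{-1}\gamma_j(K/8)+O(N^{-\infty}).
\end{equation}
The function $(1-S_K)P_{\le K/4}w_{j+1}$ is elliptic at scale $K$. Lemma \ref{l:ell} therefore implies
\[
\gamma_{j+1}(K)\lesssim\beta(K/4)+N^{-1/10}\gamma_j(K/8)+O(N^{-\infty}).
\]
By induction, $\gamma_j(K)\lesssim\beta(8^{-j}K)+N^{2-j/10}$ for $K\ge8^jN^{3/5}$.

Now let $w=w_J$ and $g=Lw-F(w)$. By \eqref{eq:rec} and the choice of $J$, we have for all $K\ge2^{-12}N^{2/3}$
\begin{equation}\label{eq:temporal}
\|(1-S_K)w\|_{\infty,2}+\tau\|(1-S_K)Lw\|_{\infty,2}+\tau\|(1-S_K)g\|_{\infty,2}\lesssim\beta(K/B_1)+N^{-20}b .
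\end{equation}
The function $g$ is supported in the time intervals $[0,\tau]$ and $[T-\tau,T]$. At distance more than $\tau$ from them, $(1-S_K)g=O(N^{-\infty})$. Hence $\|(1-S_K)g\|_{1,2}$ is also bounded by the right side of \eqref{eq:temporal}.

From now on we work with
\[
W=S_\ell w\in\mc F,\qquad G=LW-F(W).
\]
Inequality \eqref{eq:temporal} with $K=\ell$, together with \eqref{eq:beta}, shows that
\begin{equation}\label{eq:Ww}
\|W-w\|_{\infty,2}+\|G-g\|_{\infty,2}\lesssim N^{-10}b .
\end{equation}
We call a pair $(M,A)$ a \emph{level} in two cases: if $N^{2/3}\le M\le N$ and $A=N^{1/2}/M$, or if $(M,A)=(N,b)$. By \eqref{eq:beta}, \eqref{eq:temporal} and \eqref{eq:Ww}, every level satisfies
\begin{equation}\label{eq:level}
[(1-S_K)W]+\|(1-S_K)G\|_{1,2}\la A\qquad\text{for }K\ge2^{-12}M .
\end{equation}

We also record the consequences of the energy bound. Let $V=\big||u|^2-m\big|$, so that $\|V\|_{L^2_\ell}\la N^{1/2}$ and $|u|\le1+V^{1/2}$. On $[0,T]$ we have
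\[
|\nabla Lw|\lesssim\tau^{-1}|\nabla u|\qquad\text{and}\qquad|Lw|\lesssim\tau^{-1}V^{1/2}+1+|\eta'| .
\]
Since $\|1+|\eta'|\|_4\lesssim\ell^{1/2}\tau^{-3/4}$, we obtain
\begin{equation}\label{eq:basic}
\|W\|_\infty\la N^{1/2},\qquad[\nabla W]\la N^{1/2},\qquad\|LW\|_4\la N^{5/4},\qquad\|\nabla W\|_4\la N^{3/4}.
\end{equation}
The last bound follows from the second one and Lemma \ref{l:str}.

\medskip
\textbf{STEP 3: product estimates.} For $Y=(t',y)\in\R\times\R^2$, set $|Y|=|t'|^{1/2}+|y|$ and $f_Y=f(\cdot-Y)$. A \emph{kernel of scale $\mu$} is a complex measure $k$ on $\R^3$ such that
\[
\int(1+\mu|Y|)^2\dd|k|(Y)\la1 .
\]
This class is stable under convolution, and it contains the kernels of all scales larger than $N^{-2\delta}\mu$. We write $\hat k$ for the symbol of $f\mapsto k*f$.

We shall also use cut-offs to half-spaces and strips. Let $1\le\nu\le\ell$, and let $\psi$ be a fixed smooth function on $\R$ which is constant near $+\infty$ and near $-\infty$. Then $\psi((\xi_j-\alpha)/\nu)$ acts on $\mc F$ as a kernel of scale $\nu$, uniformly in $\alpha$. Indeed, we may multiply the symbol by $\varphi(\xi_j/4\ell)$, and integration by parts then bounds its kernel by $C\min\{\ell,|y|^{-1}\}(1+\nu|y|)^{-10}$. The same is true of $\psi(\omega/\nu^2)$ on functions with spectrum in $\{|\omega|\le2\ell^2\}$.

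\begin{lemma}\label{l:transl}
If $\mu\ge N^{1/2}$, then $\|W_Y-W\|_4\la N^{3/4}\mu^{-1}(1+\mu|Y|)^2$. In particular, $\|k*W\|_4\la N^{3/4}/\mu$ for every kernel $k$ of scale $\mu$ with total mass zero.
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, a translation in space costs $N^{3/4}|y|$. For a translation in time by $t'$, take $\lambda=|t'|^{-1/2}$ and use $\partial_t=i\Delta-iL$. The cost is at most
\[
2\|P_{>\lambda}W\|_4+|t'|\,\|\partial_tP_{\le\lambda}W\|_4\la N^{3/4}|t'|^{1/2}+N^{5/4}|t'|.\qedhere
\]
\end{proof}

The next lemma expresses that a fast wave sees, on average, a much smaller amplitude than $\|W\|_\infty$. We set
\[
Z_M=(N^2/M)^{1/3},
\]
so that $N^{1/3}\le Z_M\le N^{4/9}$ when $N^{2/3}\le M\le N$.

\begin{lemma}\label{l:Z}
Let $N^{2/3}\le M\le N$, and let $f\in\mc F$ have no spectrum in the interior of $\mc B_K$, where $K=2^{-12}M$. Then $\|(k*W)f\|_2\la Z_M[f]$ for every measure $k$ of total variation $\la1$.
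\end{lemma}

\begin{proof}
The assumptions on $f$ are invariant under translations, so it suffices to estimate $\|Wf\|_2$. The function $P_{\le K/4}f$ is elliptic at scale $K$. It contributes $\la N^{1/2}NM^{-2}[f]\le Z_M[f]$.

We cut $P_{>K/4}f$ into four pieces, each with spectrum in one of the half-spaces $\{\pm\xi_j\ge K/16\}$. Let $f'$ be one of them, so that $[f']\la[f]$. Choose dyadic numbers $\lambda_0\approx Z_M$ and $\lambda_1\in\,]K/256,K/128]$. By \eqref{eq:basic} and Lemma \ref{l:str},
\[
\|f'P_{>\lambda_1}W\|_2\le\|f'\|_4\|P_{>\lambda_1}W\|_4\la N^{1/4}[f]\,\frac{N^{3/4}}M\le Z_M[f].
\]
For dyadic $\lambda\in\,]\lambda_0,\lambda_1]$, we have $[P_\lambda W]\la N^{1/2}/\lambda$. Inequality \eqref{eq:bil1} gives
\[
\|f'P_\lambda W\|_2^2\la\frac{\lambda N}M\,\frac N{\lambda^2}[f]^2=\frac{Z_M^3}\lambda[f]^2,
\]
and these terms add up to the desired bound.

For the lowest frequencies we use the potential energy. Let $U=P_{\le\lambda_0}u$ and $h=\eta^{2\cdot3^J}(|U|^2-m)$. We claim that $[h]\la N^{1/2}$.

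Let $V^*$ be the sum of $V$ and of its convolution with the modulus of the kernel of $P_{\le\lambda_0}$. Then $|u|^2+|U|^2\lesssim1+V^*$. By treating the sets $\{V^*\le1\}$ and $\{V^*>1\}$ separately, we get $\big||U|^2-m\big|\lesssim|u-U|+V^*$. Thus $\|h\|_{\infty,2}\la N^{1/2}$, and $\|\Delta h\|_{\infty,2}\la\lambda_0^2N^{1/2}\la N^{3/2}$. Moreover,
\[
\partial_t|U|^2=2\re\Big(i\,\bar U\big(\Delta U-P_{\le\lambda_0}\big((|u|^2-m)u\big)\big)\Big)
\]
has $L^2_\ell$ norm $\la N^{1/2}(\lambda_0N^{1/2}+N)\la N^{3/2}$. As $|\eta'|\la N$, the claim follows.

Now \eqref{eq:bil1} yields $\|f'h\|_2^2\la\lambda_0N^2M^{-1}[f]^2\approx Z_M^4[f]^2$. Since $|P_{\le\lambda_0}w|^2\le h+1$,
\[
\|f'P_{\le\lambda_0}w\|_2^2\le\|f'h\|_2\|f'\|_2+\|f'\|_2^2\la Z_M^2[f]^2 .
\]
The same holds for all translates of $f'$. Hence it also holds with $P_{\le\lambda_0}W=S_\ell P_{\le\lambda_0}w$ in place of $P_{\le\lambda_0}w$.
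\end{proof}

Let $(M,A)$ be a level and $2^{-9}M\le K\le M$. We split $W$ as
\[
z=S_KW,\qquad v=W-z .
\]
By \eqref{eq:support}, we have $Lv=(1-S_K)\big(F(W)-F(S_{K/8}W)+G\big)$. Also,
\[
|F(W)-F(S_{K/8}W)|\la N^{1/2}\big(|W|+|S_{K/8}W|\big)\,|(1-S_{K/8})W| .
\]
Lemma \ref{l:Z} and \eqref{eq:level} give $\|Lv\|_{1,2}\la N^{1/2}Z_MA$. By Lemmas \ref{l:str} and \ref{l:transl},
\begin{equation}\label{eq:L4}
\|v\|_4\la N^{1/8}Z_M^{1/4}A\qquad\text{and}\qquad\|v\|_4\la N^{3/4}/M .
\end{equation}

Next, let $v^-=\psi(i\partial_t/K^2)v$, where $\psi=1$ on $]-\infty,-2]$ and $\psi=0$ on $[-1,\infty[$. This function is elliptic at scale $K$, so that
\begin{equation}\label{eq:vminus}
\|v^-\|_{\infty,2}\la NM^{-2}A .
\end{equation}
The functions $z$, $F(z)$ and $z^2\,\overline{(v-v^-)}$ have spectrum in $\{\omega\le6K^2\}$. Therefore, if $\hat k$ is supported in $\{\omega\ge16K^2\}$, then $k*W=k*v$ and
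\begin{equation}\label{eq:expand}
k*F(W)=k*\big(2|z|^2v+z^2\,\overline{v^-}+\mc R\big),\qquad\mc R=2z|v|^2+\bar zv^2+|v|^2v .
\end{equation}

\medskip
\textbf{STEP 4: the defect of mass conservation.} We now estimate the quantity $\mc D$ which appears in \eqref{eq:bil2}.

\begin{lemma}\label{l:D}
Let $(M,A)$ be a level and $N^{2/3}\le\mu\le M$. Let $f=k*W$, where $k$ is a kernel of scale $\mu$ and $\hat k$ is supported in $\{\omega\ge2^{-14}M^2\}$. Then
\[
[f]\la A\qquad\text{and}\qquad\mc D(f)\la N^{7/24}(N/\mu)^2A^2 .
\]
\end{lemma}

\begin{proof}
Take $K=2^{-9}M$ above. Then $f=k*v$, and $[f]\la A$ by \eqref{eq:level}. By Lemma \ref{l:Z}, the product of $f$ with any translate of $z$ or of $v$ has $\|\cdot\|_2$ norm $\la Z_MA$. Equation \eqref{eq:expand} gives
\[
Lf=2|z|^2f+2\int\big(|z_Y|^2-|z|^2\big)v_Y\dd k(Y)+k*\mc R+k*(z^2\,\overline{v^-})+k*(1-S_K)G .
\]
The first term does not contribute to $\im(\bar fLf)$. We multiply the other four by $\bar f$ and estimate them in $\|\cdot\|_1$.

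For the integral, we use $\big||z_Y|^2-|z|^2\big|\le(|z_Y|+|z|)|z_Y-z|$, Lemma \ref{l:transl} and \eqref{eq:L4}. For $k*\mc R$, we use $|\mc R|\lesssim(|z|+|v|)|v|^2$ and both parts of \eqref{eq:L4}. In both cases, the bound is
\[
Z_MA\cdot\frac{N^{3/4}}\mu\cdot N^{1/8}Z_M^{1/4}A\le N^{7/24}(N/\mu)^{17/12}A^2,
\]
because $Z_M\le N^{1/3}(N/\mu)^{1/3}$. By \eqref{eq:vminus}, the next term is bounded by
\[
Z_MA\cdot N^{1/2}\cdot NM^{-2}A\le N^{-1/6}(N/\mu)^{7/3}A^2\le(N/\mu)^2A^2 .
\]
The last term is $\la A^2$ by \eqref{eq:level}.
\end{proof}

\medskip
\textbf{STEP 5: three wave interactions.} Let $I\subset[0,T]$ be an interval, and set
\begin{equation}\label{eq:Theta}
\theta=\varphi(i\partial_t/N^{3/2})\mathbf 1_I,\qquad\Theta(t,x)=\theta(t)\chi_\ell(x)^2 .
\end{equation}
The weight $\Theta$ is real, and its spectrum lies in $\{|\omega|\le2N^{3/2},\ |\xi|\le4\}$. We have $\|\theta-\mathbf 1_I\|_{L^1(\R)}\lesssim N^{-3/2}$. As $T\la1$, we also have $\iint|\Theta f|\dd x\dd t\la\|f\|_1$ for every $f$.

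\begin{lemma}\label{l:three}
Let $N^{2/3}\le\mu\le N$ and $\nu=N^{-2\delta}\mu$. Set $M_1=\mu$ and $M_2=M_3=N$. Let $f_0$ be a translate of $S_\nu W$. For $j=1,2,3$, let $f_j$ be a translate of $k_j*W$, where $k_j$ is a kernel of scale $\mu$ and $\hat k_j=0$ on $\mc B_{M_j/64}$. Suppose that $f_1$ has spectrum in $\{|\xi|\le2N^\delta\mu\}$. Then
\[
\Big|\iint\Theta\,\bar f_0f_1f_2\bar f_3\dd x\dd t\Big|\la N^{-1/48}(N/\mu)^2b^2 .
\]
\end{lemma}

\begin{proof}
We use the levels $(\mu,N^{1/2}/\mu)$ and $(N,b)$. By \eqref{eq:level}, we have $[f_1]\la N^{1/2}/\mu$ and $[f_2],[f_3]\la b$. Bernstein's inequality and Lemma \ref{l:Z} give
\begin{equation}\label{eq:triple}
\|f_1\|_\infty\la N^{1/2},\qquad\|f_j\|_{\infty,2}\la b,\qquad\|f_0f_j\|_2\la N^{1/3}b\qquad(j=2,3).
\end{equation}

\emph{Small parts.} Suppose that we subtract from each $f_j$ a function $r_j$, with spectrum inside that of $f_j$, such that
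\begin{equation}\label{eq:small}
\|r_1\|_{\infty,2}\la N^{3/2}\mu^{-3},\qquad\|r_2\|_{\infty,2}+\|r_3\|_{\infty,2}\la b/\mu .
\end{equation}
Then $\|r_1\|_\infty\la N^{3/2}\mu^{-2}$ and $\|f_0r_j\|_2\la b$ for $j=2,3$, so \eqref{eq:triple} is preserved. We change one factor at a time. Changing $f_1$ alters the integral by $\la\|f_0f_2\|_2\|r_1\|_\infty\|f_3\|_2$. Changing $f_2$ alters it by $\la\|f_0f_3\|_2\|f_1\|_\infty\|r_2\|_2$, and the case of $f_3$ is symmetric. All three errors are $\la N^{-1/6}(N/\mu)^2b^2$, which is acceptable.

We apply this first to $r_j=\psi(2^{12}i\partial_t/M_j^2)f_j$, where $\psi=1$ on $]-\infty,\frac14]$ and $\psi=0$ on $[\frac12,\infty[$. Because $\hat k_j=0$ on $\mc B_{M_j/64}$, the function $r_j$ is elliptic at scale $M_j$. Hence $\|r_j\|_{\infty,2}\la NM_j^{-2}[f_j]$, and \eqref{eq:small} holds. We may thus assume that $\hat k_j$ is supported in $\{\omega\ge2^{-14}M_j^2\}$.

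\emph{Separated velocities.} With a smooth partition of unity in $\xi_1/\nu$, we cut $f_1$ into $O(N^{3\delta})$ pieces, each with spectrum in a strip $\{|\xi_1-\alpha|\le\nu\}$. It suffices to treat one piece, which we still call $f_1$. We cut each of $f_2$ and $f_3$ into three pieces, with spectra in
\[
\{\xi_1\le\alpha-2\nu\},\qquad\{|\xi_1-\alpha|\le4\nu\},\qquad\{\xi_1\ge\alpha+2\nu\}.
\]
All these cut-offs act as kernels of scale $\mu$. Lemma \ref{l:D} and \eqref{eq:triple} therefore apply to all the pieces.

Suppose that $f_2$ is one of the two outer pieces. Inequality \eqref{eq:bil2}, with $h=f_1$ and $\lambda/\nu\la1$, gives
\[
\|f_1f_2\|_2^2\la N^{7/24}(N/\mu)^2\,\frac N{\mu^2}\,b^2 .
\]
The integral is then bounded by
\[
\|f_0f_3\|_2\|f_1f_2\|_2\la N^{\frac13+\frac7{48}-\frac12}(N/\mu)^2b^2=N^{-1/48}(N/\mu)^2b^2 .
\]
The same argument applies if $f_3$ is an outer piece.

\emph{Non-resonance.} In the remaining case, $f_1$, $f_2$ and $f_3$ have spectrum in $\{|\xi_1-\alpha|\le4\nu\}$. We replace each $f_j$ by $\varphi(L/\nu M_j)f_j$. By Lemma \ref{l:ell}, the differences have norm $\la N(\mu M_j)^{-1}[f_j]$, so they satisfy \eqref{eq:small}.

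We claim that the integral now vanishes. If not, there are points $(\omega^j,\xi^j)$ in the spectra of the $f_j$ such that
\[
|\xi^1+\xi^2-\xi^3|\lesssim\nu,\qquad|\omega^1+\omega^2-\omega^3|\lesssim\nu^2+N^{3/2}\lesssim\nu N,\qquad\big|\omega^j-|\xi^j|^2\big|\le2\nu M_j .
\]
As $|\xi^j|\le2\ell$, these relations imply
\[
|\xi^1\cdot\xi^2|\lesssim\nu\ell=N^{-\delta}\mu N .
\]
On the other hand, $\xi^j_1=\alpha+O(\nu)$ for all three indices. The first relation then forces $\alpha=O(\nu)$, and so $|\xi_1^j|\lesssim\nu$. Since $\omega^j\ge2^{-14}M_j^2$, we also have $|\xi^j|\gtrsim M_j$, and hence $|\xi^j_2|\gtrsim M_j$. It follows that $|\xi^1\cdot\xi^2|\gtrsim\mu N$. This is a contradiction for large $N$.
\end{proof}

\medskip
\textbf{STEP 6: the mass balance at frequency $N$.} Let $q\in C_c^\infty(]\frac1{16},16[)$ be equal to $1$ on $[\frac18,8]$. We set
\[
Q=q(i\partial_t/N^2),\qquad a=QW,\qquad\tilde P=\sum_{N/8\le M\le8N}P_M .
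\]
We use the splitting $W=z+v$ of Step 3 with the level $(N,b)$ and $K=N/64$. Then $a=Qv$, and \eqref{eq:temporal} gives $\|a\|_{\infty,2}\lesssim b$, without any loss in $N^\delta$.

The functions $P_N(1-Q)W=P_N(1-Q)v$ and $(1-\tilde P)a$ are elliptic at scale $N$, so their $\|\cdot\|_{\infty,2}$ norms are $\la b/N$. This has three consequences. First,
\begin{equation}\label{eq:c1}
\|\nabla a\|_{\infty,2}\lesssim Nb .
\end{equation}
Second, by \eqref{eq:Ww},
\begin{equation}\label{eq:c2}
\|P_Nu(t)\|_{L^2_\ell}\lesssim\|a(t)\|_{L^2_\ell}+N^{-1/2}b\qquad\text{for }t\in[\tau,T-\tau].
\end{equation}
Third, the kernel of $Q$ is concentrated on the time scale $N^{-2}\ll\tau$, so \eqref{eq:Ww} and \eqref{eq:short} give
\begin{equation}\label{eq:c3}
\|a(2\tau)\|_{L^2_\ell}\lesssim\sum_{N/8\le M\le8N}\|P_Mu_0\|_{L^2_\ell}+N^{-\delta}b .
\end{equation}
In both cases we have taken $\delta$ small.

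Let $I=[2\tau,t_1]$ with $t_1\le T-2\tau$. We integrate \eqref{eq:mass} for $a$ against $\chi_\ell^2$ over $I\times\M$. By \eqref{eq:c1}, the flux term is $\lesssim T\ell^{-1}Nb^2\le N^{-\delta/2}b^2$.

In the source term, $La=QF(W)+QG$. On $I$, the $L^2_\ell$ norm of $QG$ is $O(N^{-10}b)$, by \eqref{eq:Ww} and the support of $g$. Also $\|QF(W)\|_{\infty,2}\lesssim\|F(W)-F(z)\|_{\infty,2}\la Nb$. We may therefore replace $\mathbf 1_I$ by the function $\theta$ of \eqref{eq:Theta}, at a cost $\la N^{-1/2}b^2$. With \eqref{eq:expand}, we obtain
\begin{equation}\label{eq:balance}
\|\chi_\ell a(t_1)\|_{L^2}^2\le\|\chi_\ell a(2\tau)\|_{L^2}^2+CN^{-\delta/2}b^2+2|\mc I|,
\end{equation}
where
\[
\mc I=\im\iint\Theta\,\bar a\,Q\big(2|z|^2v+z^2\,\overline{v^-}+\mc R\big)\dd x\dd t .
\]
We claim that $|\mc I|\la N^{-1/48}b^2$. By Lemma \ref{l:Z} and \eqref{eq:L4}, we have for all $Y$
\begin{equation}\label{eq:tools}
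\|z_Ya\|_2\la N^{1/3}b,\qquad\|a\|_4+\|v\|_4\la\min\{N^{5/24}b,\ N^{-1/4}\}.
\end{equation}

\emph{The conjugate term.} By \eqref{eq:vminus}, the term $z^2\,\overline{v^-}$ contributes $\la N^{1/3}b\cdot N^{1/2}\cdot b/N=N^{-1/6}b^2$.

\emph{The term $\mc R$.} The part $|v|^2v$ contributes $\la N^{-1/2}N^{5/12}b^2=N^{-1/12}b^2$. In the other two parts, write $z=S_\nu W+(z-S_\nu W)$ with $\nu=N^{1-2\delta}$. Lemma \ref{l:transl} gives $\|z-S_\nu W\|_4\la N^{-1/4}$, so this difference also contributes $\la N^{-1/12}b^2$. Up to conjugation, what remains is an average of integrals covered by Lemma \ref{l:three} with $\mu=N$, where $(f_1,f_2,f_3)$ are translates of $(v,v,a)$ or of $(v,a,v)$. It is $\la N^{-1/48}b^2$.

\emph{The potential term.} Since $\Theta|z|^2|a|^2$ is real, only the commutator of $Q$ and $|z|^2$ contributes. If $k_Q$ is the kernel of $Q$, then
\[
\big(Q(|z|^2v)-|z|^2a\big)(t)=-\int_\R\int_0^1t'k_Q(t')\,\big(\partial_t|z|^2\big)(t-\sigma t')\,v(t-t')\dd\sigma\dd t',
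\]
and $\int|t'k_Q(t')|\dd t'\lesssim N^{-2}$. It therefore suffices to bound
\[
N^{-2}\iint\Theta\,\bar z\,(\partial_tz)\,v\,\bar a\dd x\dd t\qquad\text{and}\qquad N^{-2}\iint\Theta\,\bar z\,(\partial_tz)\,a\,\bar v\dd x\dd t,
\]
uniformly over translations of the factors, which we omit from the notation. Let $\mu_0\in[N^{2/3},2N^{2/3}[$ be dyadic, and write
\[
\partial_tz=\partial_tS_{\mu_0}W+\sum_{\mu_0<\mu\le N/64}\mu^2W_\mu,\qquad W_\mu=\mu^{-2}\partial_t(S_\mu-S_{\mu/2})W,
\]
where $\mu$ is dyadic. Lemma \ref{l:transl} gives $\|\partial_tS_{\mu_0}W\|_4\la\mu_0N^{3/4}$ and $\|W_\mu\|_4\la N^{3/4}/\mu$. By \eqref{eq:tools}, the first term contributes
\[
\la N^{-2}\cdot N^{1/3}b\cdot N^{\frac23+\frac34}\cdot N^{5/24}b=N^{-1/24}b^2 .
\]
In the term with index $\mu$, we split the undifferentiated factor as $z=S_\nu W+(z-S_\nu W)$, now with $\nu=N^{-2\delta}\mu$. By Lemma \ref{l:transl} and \eqref{eq:tools}, the difference contributes
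\[
\la\frac{\mu^2}{N^2}\Big(\frac{N^{3/4}}\mu\Big)^2N^{5/12}b^2=N^{-1/12}b^2 .
\]
To the part $S_\nu W$ we apply Lemma \ref{l:three} with $f_1=W_\mu$. The factor $\mu^2/N^2$ cancels the loss in that lemma, and leaves $N^{-1/48}b^2$. There are $O(\log N)$ values of $\mu$, so the claim is proved.

We have shown that $|\mc I|\lesssim N^{C\delta-\frac1{48}}b^2$, where $C$ does not depend on $s$ or $\delta$. We now fix $\delta$ so small that this is $\lesssim N^{-\delta}b^2$. Taking the supremum over translates of $\chi_\ell$ in \eqref{eq:balance}, we get
\[
\|a(t_1)\|_{L^2_\ell}\lesssim\|a(2\tau)\|_{L^2_\ell}+N^{-\delta/4}b .
\]
With \eqref{eq:c2} and \eqref{eq:c3}, this proves \eqref{eq:gain} on $[2\tau,T-2\tau]$. By Step 1, the proof of Theorem \ref{t:gain} is complete.\qed

\section{Global Existence of Solutions}\label{s:global}

\begin{proof}[Proof (of Theorem \ref{t:main})]
We take $\epsilon=\delta/4$ and $\kappa=2/\delta$. On the cylinder, \eqref{eq:growth} holds for every $u_0\in C_b^\infty$, say with $m=0$, so the two cases can be treated together. Uniqueness and continuous dependence are contained in Proposition \ref{p:local}. Since $\bar u(-t)$ also solves the equation, we only consider positive times. Let $u$ be the maximal solution, defined on $[0,T^*[$.

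\medskip
\textbf{STEP 1: local energy balance.} Set $\dot u=i\big(\Delta u-(|u|^2-m)u\big)=\partial_tu+imu$. A direct computation gives $\partial_t\en(u)=\dv\re(\bar{\dot u}\,\nabla u)$. Therefore
\begin{equation}\label{eq:flux}
\Big|\frac{\rm d}{{\rm d}t}\int\chi_\ell^2\,\en(u)\dd x\Big|\lesssim\frac1\ell\|\dot u\|_{L^2_\ell}\|\nabla u\|_{L^2_\ell}.
\end{equation}
Fix $T\ge1$ and a dyadic number $R\ge\max\{T^{2/\delta},R_*\}$, where $R_*\ge R_{s_0}(u_0)$ will depend only on $u_0$. For $T'<\min\{T,T^*\}$, define
\[
\Phi(T')=\sup_{0\le t\le T'}\max\Big\{\frac{\|u(t)\|_{L^\infty}^2}{R^{1+2\delta}},\ \sup_{N\ge R}\frac{\mc E_{N^{1+\delta}}(t)}{N^{1+2\delta}}\Big\},
\]
where $N$ is dyadic. By \eqref{eq:growth} and the choice of $\epsilon$,
\begin{equation}\label{eq:initial}
\mc E_{N^{1+\delta}}(0)\lesssim A_0N^{1+\frac32\delta}.
\end{equation}
Thus $\Phi(0)\le\frac12$ if $R_*$ is large. On compact subintervals of $[0,T^*[$, the right side of \eqref{eq:flux} is at most $C(u)\ell$. It follows that $\Phi$ is finite and continuous.

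\medskip
\textbf{STEP 2: closing the estimates.} Suppose that $\Phi(T')\le1$. Then $(H_N)$ holds on $[0,T']$ for every dyadic $N\ge R$. Fix such an $N$, and let $\ell=N^{1+\delta}$. Corollary \ref{c:decay}, applied with $s=s_0$ and with $N$ in place of $R$, gives
\[
\|\Delta u\|_{L^2_\ell}\lesssim N\|\nabla u\|_{L^2_\ell}+\sum_{M>N}M^2a_M\lesssim N^{\frac32+\delta}.
\]
We also have $\|(|u|^2-m)u\|_{L^2_\ell}\lesssim N^{1+2\delta}$. The right side of \eqref{eq:flux} is therefore $O(N^{1+\delta})$. Since $T'\le N^{\delta/2}$, inequality \eqref{eq:initial} yields
\begin{equation}\label{eq:improved}
\mc E_{N^{1+\delta}}(t)\lesssim(1+A_0)N^{1+\frac32\delta}\qquad\text{for }t\le T'\text{ and }N\ge R.
\end{equation}

Now let $\mc E=\mc E_{R^{1+\delta}}(t)$. By Bernstein's inequality, $\|P_1u\|_{L^\infty}\lesssim1+\mc E^{1/4}$, and $\|P_Mu\|_{L^\infty}\lesssim\mc E^{1/2}$ for $M\ge2$. We use these bounds for $M\le R^2$, and Corollary \ref{c:decay} for $M>R^2$:
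\[
\|u(t)\|_{L^\infty}\lesssim1+\mc E^{1/2}\log R+\sum_{M>R^2}Ma_M\lesssim1+\mc E^{1/2}\log R .
\]
With \eqref{eq:improved}, this shows that $\Phi(T')\le C(1+A_0)R^{-\delta/2}\log^2R$. This is at most $\frac12$ if $R_*$ is large.

By continuity, $\Phi\le1$ on $[0,\min\{T,T^*\}[$. In particular $u$ is bounded there, and Proposition \ref{p:local} implies that $T^*>T$. As $T$ is arbitrary, the solution is global.

\medskip
\textbf{STEP 3: polynomial bounds.} Let $j\ge0$ and $s=\max\{s_0,j+2\}$. Take for $R$ the smallest dyadic number larger than $T^{2/\delta}$, $R_*$ and $R_s(u_0)$. By Step 2 and Corollary \ref{c:decay}, we have for $t\le T$
\[
\|\nabla^ju(t)\|_{L^\infty}\lesssim R^j\|u(t)\|_{L^\infty}+\sum_{M>R}M^{j+1}a_M\lesssim_jR^{j+\frac12+\delta}.
\]
Since $R\le C(j,u_0)T^\kappa$, this proves \eqref{eq:poly}.
\end{proof}

\end{document}
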